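\documentclass[11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\g}{\mathfrak g}
\newcommand{\z}{\mathfrak z}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\title{A characterization of the locally algebraizable\\
real analytic generic submanifolds of $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give necessary and sufficient conditions for a minimal, essentially finite real analytic generic submanifold of $\C^n$ to be locally biholomorphic to a real algebraic one. At a finitely nondegenerate point where the Lie algebra of infinitesimal automorphisms has trivial center, the condition is that the differential equations of the Segre varieties be algebraic in the derivatives. It can be tested in any coordinates. A nontrivial center adds one obstruction, carried by an abelian integral. A degenerate point adds one more, carried by a discriminant.
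\end{abstract}

\section{Introduction}

A real analytic submanifold $M$ of $\C^n$ is \emph{locally algebraizable} at a point $p$ when some holomorphic chart at $p$ carries it into a real algebraic set of the same dimension. X.~Huang, S.~Ji and S.S.T.~Yau \cite{HJY} found the first explicit Levi nondegenerate hypersurface without this property. They used the fact that the relations, or syzygies, among the Cartan--Chern--Moser invariants of an algebraic hypersurface are algebraic. H.~Gaussier and J.~Merker \cite{GM1,GM2} obtained necessary conditions in every codimension for tubes whose only symmetries are translations. F.~Forstneri\v c \cite{Fo} showed that most submanifolds are not algebraizable, and D.~Zaitsev \cite{Za} derived explicit obstructions from the jets of Segre varieties. The problem of finding a necessary \emph{and sufficient} condition is posed in \cite[Open problem 3.38]{MP}. J.~Gregorovi\v c and I.~Kossovskiy \cite{GK}, who describe it as open even for Levi nondegenerate hypersurfaces, proved that algebraic syzygies do not suffice. They used a second obstruction, the jet transcendence degree, and asked whether the two obstructions together are complete.

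In this paper we solve the problem at every minimal, essentially finite point, in any dimension and codimension. This covers all points of all compact real analytic hypersurfaces of $\C^n$, $n\geq2$. The main idea is that Segre chains have natural parameters, given by jets of Segre varieties. Under a condition which involves only the Segre varieties through one point at a time, all the jets of $M$ and of its infinitesimal automorphisms at the end of a chain are algebraic functions of these parameters. These jets locate the end point up to the action of the center of the symmetry algebra.

The reflection of jets and its iteration along Segre chains go back to Webster \cite{We} and to Baouendi, Ebenfelt and Rothschild \cite{BER96,BER99}, who applied them to mappings. Adjoining the infinitesimal automorphisms to a geometric structure in order to isolate their centralizer is a device of Gromov \cite{Gr}.

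\section{Statement of the results}

Let $M\subset\C^n$ be a real analytic generic submanifold through $0$, of codimension $d\geq1$ and CR dimension $m=n-d\geq1$. Its complexification is a submanifold $\cM\subset X\times Y$, where $X,Y$ are neighborhoods of $0$ in $\C^n$ and $M=\{x:(x,\bar x)\in\cM\}$. In suitable linear coordinates $x=(z,w)\in\C^m\times\C^d$ it is a graph $w=\Theta(z,y)$. The \emph{Segre varieties} are $Q_y=\{x:(x,y)\in\cM\}$ and $Q'_x=\{y:(x,y)\in\cM\}$. We say that $M$ is \emph{minimal} at $0$ if the local CR orbit of $0$ is open. It is \emph{finitely nondegenerate} (resp.\ \emph{essentially finite}) at $0$ if, for some $\ell$, the map
\begin{equation}\label{jet}
y\longmapsto\big(\partial_z^\beta\Theta(0,y)\big)_{|\beta|\leq\ell}
\end{equation}
is an immersion (resp.\ is finite) at $0$. Let $\g$ be the complexification of the Lie algebra of infinitesimal automorphisms of $(M,0)$, which are not required to vanish at $0$. Let $\z$ be the center of $\g$.

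Suppose $M$ finitely nondegenerate at $0$. Choose $m$ derivatives $P_j=\partial_z^{\beta^j}\Theta_{k_j}$, with $1\leq|\beta^j|\leq\ell$, such that $y\mapsto(P(0,y),\Theta(0,y))$ is invertible. Then $(z,w,P)$ is a chart of $\cM$, and the Segre varieties are the solutions of a holomorphic system
\begin{equation}\label{pde}
\partial_z^\beta w=\Phi_\beta(z,w,P),\qquad 1\leq|\beta|\leq\ell+1 .
\end{equation}
Consider the following condition.

\medskip
\noindent{\bf (A)} \emph{For each fixed $(z,w)$ near $0$, the functions $\Phi_\beta(z,w,\cdot)$ are algebraic.}
\medskip

\noindent Nothing is required of the dependence on $(z,w)$. Condition (A) does not depend on the coordinates (see \S\ref{s31}), so it is necessary for algebraizability. For Levi nondegenerate tube hypersurfaces it is the condition of \cite[Th\'eor\`eme 2]{GM1}. For general Levi nondegenerate hypersurfaces it is the vanishing of the jet transcendence degree of \cite{GK}; compare also \cite{Za}.

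In \S\ref{s32} we construct holomorphic charts at $0$, called \emph{Segre charts}. They are obtained from $\Theta$ by finitely many differentiations, substitutions and applications of the implicit function theorem.

\begin{theorem}\label{t1}
Let $M$ be minimal and finitely nondegenerate at $0$, and fix any Segre chart.

\noindent{\bf (a)} $M$ is locally algebraizable at $0$ if and only if it is algebraic in this chart.

\noindent{\bf (b)} Condition {\rm (A)} holds if and only if, in this chart, the system \eqref{pde} is algebraic in all its variables.

\noindent{\bf (c)} Suppose that $M$ is connected, and minimal and finitely nondegenerate everywhere. If it is locally algebraizable at one point, it is so at every point. Moreover $\dim\z$ does not depend on the point.
\end{theorem}

Our main result is the following criterion.

\begin{theorem}\label{t2}
Let $M$ be minimal and finitely nondegenerate at $0$.

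\noindent{\bf (a)} If $\z=0$, then $M$ is locally algebraizable at $0$ if and only if {\rm (A)} holds.

\noindent{\bf (b)} In general, {\rm (A)} implies that the $\z$-valued holomorphic germ $h$ defined by \eqref{hol} has an algebraic differential. The manifold $M$ is locally algebraizable at $0$ if and only if {\rm (A)} holds together with:

\smallskip
\noindent{\bf (B)} There is a commutative complex algebraic group $G$ with Lie algebra $\z$ such that $\exp_G\circ\, h$ is algebraic.
\end{theorem}

The map $h$ measures the displacement along the orbits of $\z$ produced by a Segre chain. By (b) it is an abelian integral, so (B) is an instance of the classical reduction problem for such integrals. When $\dim\z=1$, it says that $h$, or $e^{ch}$ for some $c\neq0$, or $\wp(h)$ for some lattice, is algebraic.

For a Levi nondegenerate hypersurface, (A) can be read off a small part of the Chern--Moser normal form \cite{CM}. Write a normal form at $p\in M$ as
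\[
\im w=\langle z,\bar z\rangle+\sum_{j,k\geq2}F_{jk}(z,\bar z,\operatorname{Re}w),
\qquad\text{and put}\qquad f_p(z,\chi)=\sum_{k\geq2}F_{2k}(z,\chi,0).
\]

\begin{corollary}\label{c1}
Let $M\subset\C^n$ be a connected Levi nondegenerate real analytic hypersurface with $\z=0$. If $M$ is locally algebraizable, then $f_p$ is algebraic for every $p$. Conversely, if $f_p$ is algebraic for all $p$ in a subset of $M$ of positive measure, then $M$ is locally algebraizable at every point.
\end{corollary}

In $\C^2$ the system \eqref{pde} is a single equation $w''=\Phi(z,w,P)$, with $P=w'$. For $D\geq3$, let $W_D$ be the Wronskian with respect to $P$ of the monomials $P^i\Phi^j$, $i+3j\leq D$. Each $W_D$ is a relative differential invariant, and $W_3$ is a multiple of Cartan's umbilical tensor $\Phi_{PPPP}$.

\begin{corollary}\label{c2}
Let $M\subset\C^2$ be a connected Levi nondegenerate real analytic hypersurface. Then $\dim\z\leq2$, and the following holds.

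\noindent{\bf (a)} If $\z=0$, then $M$ is locally algebraizable if and only if $W_D\equiv0$ for some $D$.

\noindent{\bf (b)} If $\dim\z=1$, then at a generic point $M$ can be written $\im w=\varphi(z,\bar z)=z\bar z+O(z^2\bar z^2)$, with $\partial/\partial w$ central. It is locally algebraizable if and only if $\varphi$, or $e^{c\varphi}$ for some $c\in\C^*$, or $\wp(\varphi)$ for some lattice, is algebraic.

\noindent{\bf (c)} If $\dim\z=2$, then at a generic point $M$ is the tube over a curve $C\subset\mathbb R^2$ through $0$, with the translations central. It is locally algebraizable if and only if $\exp_G(C)$ lies in an algebraic curve, for some commutative complex algebraic group $G$ with Lie algebra $\C^2$.
\end{corollary}

We turn to degenerate points. If $M$ is essentially finite at $0$, its finitely nondegenerate points are dense near $0$. Algebraizability at these points is necessary for algebraizability at $0$, and is settled by Theorem~\ref{t2}.

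\begin{theorem}\label{t3}
Let $M$ be minimal and essentially finite at $0$, and locally algebraizable at its finitely nondegenerate points near $0$. Let $\phi:(\C^n,0)\to(\C^n,0)$ be the finite holomorphic germ constructed from the Segre varieties in Section~\ref{s5}. Then $M$ is locally algebraizable at $0$ if and only if

\smallskip
\noindent{\bf (C)} the set of critical values of $\phi$ lies in an algebraic hypersurface.
\end{theorem}

Neither (B) nor (C) can be omitted.

\begin{corollary}\label{c3}
{\bf (a)} The strictly pseudoconvex hypersurface $\im w=|z|^2+\log(1+|z|^2)$ of $\C^2$ satisfies {\rm (A)} and is nowhere locally algebraizable.

\noindent{\bf (b)} The finite type hypersurface $\im w=|z^2+e^w-1|^2$ is locally algebraizable at its points near $0$ with $z\neq0$, but not at $0$.
\end{corollary}

The Cartan--Chern invariants of an algebraic system \eqref{pde} are algebraic functions. By Theorem~\ref{t1}(b), the condition of \cite{HJY} is therefore a consequence of (A). The question of \cite{GK} thus has a positive answer when $\z=0$, and a negative answer in general. Points which are not minimal, or not essentially finite, are not treated here.

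\section{Proof of Theorem \ref{t1}}

\subsection{Algebraic functions with parameters}\label{s31}

Algebraic maps are always holomorphic. We use their standard properties (see \cite[Chapter V]{BERb}). They are stable under composition, differentiation and the implicit function theorem. A holomorphic map on a domain which is algebraic near one point is algebraic. A submanifold which is locally the preimage of an algebraic set under an algebraic map is algebraic. Finally, $M$ is algebraic if and only if $\cM$ is.

The next lemma is a variant of the separate algebraicity theorem of \cite{BM}.

\begin{lemma}\label{l1}
Let $f(t,s)$ be holomorphic on a product $T\times U$ of polydiscs centered at $0$.

\noindent{\bf (a)} The set of $t$ such that $f(t,\cdot)$ is algebraic is either $T$ or a countable union of proper analytic subsets. In the first case, every derivative of $f$ is algebraic in $s$ for all $t$.

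\noindent{\bf (b)} If $f$ is algebraic in $s$ for all $t$, and its Taylor coefficients at $s=0$ are algebraic in $t$, then $f$ is algebraic.

\noindent{\bf (c)} Let $b$ be a germ of holomorphic submersion on $\C^a$ whose fibers are algebraic and whose distribution $\ker db$ is algebraic. Then the retraction along the fibers onto a transversal affine subspace is algebraic. In particular, $b$ is algebraic for a suitable chart of its target.
\end{lemma}

\begin{proof}
(a) Let $A_D(t)$ be the matrix whose columns list the Taylor coefficients at $s=0$ of the functions $s^\alpha f^j$, $|\alpha|+j\leq D$. The set $T_D$ where these columns are dependent is analytic, and $f(t,\cdot)$ is algebraic exactly when $t\in\bigcup_DT_D$. This gives the alternative. In the first case some $T_D$ equals $T$, by Baire's theorem. The columns are then dependent over the fraction field $K$ of $\mathcal O(T)$, so $f$ is algebraic over $K(s)$. Since $K(s)$ is stable under differentiation, the derivatives of $f$ are algebraic over it too. They are thus algebraic in $s$ for $t$ in a dense open set, hence for all $t$ by the alternative.

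(b) The entries of $A_D$ now lie in the subfield of algebraic elements of $K$, so the columns are dependent over that subfield.

(c) In affine coordinates $(t',t'')$, write the fibers as graphs $t''=f(c,t')$ with $f(c,0)=c$. Then $\partial_{t'}f=A(t',f)$ with $A$ algebraic, so the Taylor coefficients of $f$ at $t'=0$ are algebraic in $c$. By (b), $f$ is algebraic. Hence $c$ is an algebraic function of $(t',t'')$.
\end{proof}

Total differentiation of \eqref{pde} gives functions $\Phi_\beta$ for all $\beta$. Under (A), they are all algebraic in $P$ by Lemma~\ref{l1}(a). So (A) means that, for all $x$ near $0$ and all $k\geq\ell$, the $k$-jets at $x$ of the Segre varieties through $x$ form an $m$-dimensional algebraic submanifold of the space of $k$-jets of submanifolds at $x$. Changes of coordinates act algebraically on that space, so (A) is invariant. By reality, (A) also holds with $X$ and $Y$ exchanged.

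\subsection{Reflection of frames and Segre charts}\label{s32}

Let $\pi,\pi'$ be the projections of $\cM$ to $X,Y$. A \emph{chain} of length $k$ from $q\in\cM$ is a sequence $q_0=q,q_1,\dots,q_k$ in $\cM$ in which the odd steps preserve $\pi$ and the even steps preserve $\pi'$. Call $q$ \emph{regular} if two conditions hold:
\begin{itemize}
\item in coordinates centered at $q$, the map \eqref{jet} and its analogue with $X,Y$ exchanged are immersions for some $\ell$;
\item on the chains of length $d+1$ near the constant chain, the component of $q_{d+1}$ moved by the last step has generic rank $n$.
\end{itemize}
At $q=0$ the second condition is the minimality criterion of Baouendi, Ebenfelt and Rothschild \cite[Chapter X]{BERb}. Both conditions are open. In Sections 3 and 4 we may therefore assume that $\cM$ is connected and that all its points are regular.

A \emph{frame} at $q$ is a germ of product biholomorphism
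\[
u=(\Psi,\Psi'):(\C^n_Z\times\C^n_\zeta,0)\to(X\times Y,q).
\]
It is \emph{algebraic} if $u^{-1}(\cM)$ is algebraic. A \emph{symmetry} is a product vector field $\xi=(\xi^X(x),\xi^Y(y))$ tangent to $\cM$. The germs of symmetries at $q$ form a Lie algebra $\g_q$. We have $\g_0=\g$, because the infinitesimal automorphisms of $M$ are the fixed points of the conjugation $(\xi^X,\xi^Y)\mapsto(\bar\xi^Y,\bar\xi^X)$.

Let $u_t=(\Psi_t,\Psi'_t)$, $t\in(\C^a,0)$, be a holomorphic family of frames with $u_0(0)=q$. Its \emph{reflection} is defined in two steps. After a constant linear change of $Z=(z,w)$, write $u_t^{-1}(\cM)$ as $w=\Theta(t;z,\zeta)$, and choose the derivatives $P$ as in Section 2, at $t=0$. First \emph{normalize}, by composing $\Psi'_t$ with the inverse of $\zeta\mapsto(P(t;0,\zeta)-P(t;0,0),\Theta(t;0,\zeta))$. With $\zeta=(\chi,\tau)\in\C^m\times\C^d$, we then have
\begin{equation}\label{norm}
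\Theta(t;0,\chi,\tau)=\tau,\qquad P(t;0,\chi,\tau)=\chi+c(t).
\end{equation}
Then \emph{slide}, by setting
\[
u_{t,s}(Z,\chi,\tau)=u_t(Z,\chi+s,\tau),\qquad s\in(\C^m,0).
\]
By \eqref{norm}, this is a family of frames, and $s\mapsto u_{t,s}(0)$ parametrizes the fiber of $\pi$ through $u_t(0)$.

Start from any single frame at $q$, and reflect $\mu=2d+4$ times, exchanging the roles of $X$ and $Y$ each time. Let $\eps_k(t_1,\dots,t_k)\in\cM$, $t_i\in\C^m$, be the center of the frame after $k$ reflections. Then $(t_1,\dots,t_k)$ are coordinates on the manifold of chains of length $k$ near the constant chain, and $\eps_k$ is the end point. Put $\eps=\eps_\mu$, and let $T\subset\C^{m\mu}$ be a polydisc centered at $0$ on which the construction is defined.

A \emph{base point} is a point $t^0=(t^0_1,\dots,t^0_{\mu-1},0)\in T$ such that $\eps(t^0)=q$ and $\eps_{\mu-1}$ is a submersion at $(t^0_1,\dots,t^0_{\mu-1})$. Base points exist arbitrarily near $0$. Indeed, take a small chain $(q_0,\dots,q_{d+1})$ at which the rank $n$ is attained. Each further step is a fiber product with $\pi$ or $\pi'$, so the end point map is a submersion onto $\cM$ at every longer chain extending this one. The chain $(q_0,\dots,q_{d+1},q_{d+1},q_d,\dots,q_0,q_0)$ gives a base point.

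Fix a base point $t^0$. Choose an $n$-dimensional affine subspace $S\ni t^0$ on which $\pi\circ\eps$ is a local biholomorphism at $t^0$. The inverse of $\pi\circ\eps|_S$ is a \emph{Segre chart}. Using $\pi'$, one gets Segre charts of $Y$.

We shall need to know how vector fields reflect. In a normalized family, let $\eta$ be either $u_t^*\xi$ for a symmetry $\xi$, or
\[
\eta_j:=(du_t)^{-1}\,\partial u_t/\partial t^{(j)},
\]
where $t^{(j)}$ is a scalar component of $t$. Put $\delta=0$ in the first case and $\delta=1$ in the second. The field $\delta\,\partial/\partial t^{(j)}-\eta$ is tangent to $\{w=\Theta(t;z,\zeta)\}$. With $\eta^X=(\eta^z,\eta^w)$, this reads
\begin{equation}\label{tang}
\Theta_\zeta\,\eta^Y(t;\zeta)=\eta^w(t;z,\Theta)-\Theta_z\,\eta^z(t;z,\Theta)+\delta\,\Theta_{t^{(j)}} .
\end{equation}
Evaluate at $z=0$ this identity and those of its $z$-derivatives which correspond to $P$. By \eqref{norm}, the left sides are the components of $\eta^Y$. Hence
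\begin{equation}\label{refl}
\eta^Y(t;\chi,\tau)=\sum_{|\alpha|\leq\ell}C_\alpha\cdot\partial_Z^\alpha\eta^X(t;0,\tau)+\delta\,C,
\end{equation}
where the entries of $C_\alpha$ and $C$ are polynomials in the derivatives of $\Theta$ at $(t;0,\chi,\tau)$.

\subsection{Uniqueness and propagation}

The next lemma uses neither (A) nor the reality of $\cM$. Parts (a) and (b) are versions of results of \cite{BER96,BER99}. We include proofs because we need them at non-real points.

\begin{lemma}\label{l2}
{\bf (a)} Every formal symmetry at $q$ converges, and is determined by its $\mu\ell$-jet.

\noindent{\bf (b)} If $u$ is an algebraic frame at $q$, then $u^{-1}\circ\eps$ is algebraic near $t=0$, whatever initial frame is used to define $\eps$. Two algebraic frames at $q$ differ by an algebraic map.

\noindent{\bf (c)} Neither $\dim\g_q$ nor the existence of an algebraic frame at $q$ depends on $q\in\cM$.
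\end{lemma}

\begin{proof}
(a) Formula \eqref{refl} also holds for a formal symmetry $\xi$. By induction, after $k$ reflections the Taylor coefficients of order at most $i$ of $u_t^*\xi$ are linear functions of $j_q^{i+k\ell}\xi$, with coefficients convergent in $t$. So $\xi^X\circ\pi\eps$ and $\xi^Y\circ\pi'\eps$ converge, and they vanish if $j_q^{\mu\ell}\xi=0$. The maps $\pi\eps$ and $\pi'\eps$ have generic rank $n$. Composition with such a map is injective on formal series in $n$ variables, and a series whose composite converges is itself convergent \cite{EH}.

(b) We first show that $\eps$ depends only on the $(\mu\ell+1)$-jet of the initial frame. Let $u_t,\hat u_t$ be two families with the same $k$-jets at $0$, where $k>\ell$, and let $u_t$ be normalized. Write $\hat\Psi_t=\Psi_t\circ H$ with $H=\mathrm{id}+O(|Z|^{k+1})$. In the frame $(\hat\Psi_t,\Psi'_t)$, the graphing function $\hat\Theta$ of $\cM$ solves
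\[
H^w(z,\hat\Theta)=\Theta\big(t;H^z(z,\hat\Theta),\chi,\tau\big).
\]
It lies in the ideal $I=(z,\tau)$, so $\hat\Theta\equiv\Theta$ modulo $I^{k+1}$. The two normalized charts of $Y$ therefore agree to order $k-\ell$ along $\tau=0$. Hence the reflected families have the same $(k-\ell)$-jets, which proves the claim.

After composing $u$ with a polynomial map, we may thus assume that $u$ is the initial frame. Every step of the construction is then algebraic, and so is $u^{-1}\circ\eps$. If $\hat u$ is another algebraic frame, $\hat u^{-1}\circ\eps$ is algebraic too. Since $\pi\eps$ and $\pi'\eps$ are submersions at points arbitrarily near $0$, both factors of $\hat u^{-1}\circ u$ are algebraic.

(c) Since base points exist, every point near $q$ is joined to $q$ by finitely many paths in fibers of $\pi$ and $\pi'$. By symmetry, it suffices to compare two points $q=(x,y)$ and $\hat q=(x,\hat y)$ of a connected component $L$ of $\pi^{-1}(x)$. Take a chart $Z$ centered at $x$, coming from an algebraic frame at $q$ if there is one. After a linear change, the germs of $Q_y$ and $Q_{\hat y}$ at $x$ are graphs over $z$. Choose $P$ so that $\zeta=(P,\Theta)|_{z=0}$ is a chart of $Y$ at $\hat y$.

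The points of $L$ where the Segre variety is a graph and $\zeta$ is a chart form a dense connected open set. Join a point close to $q$ to $\hat q$ by a path in this set. Along the path, the graphing function $\Theta(z,\zeta)$ continues analytically. If $Z$ comes from an algebraic frame, this function is algebraic at the start, hence also at $\hat q$. Similarly, for $\xi\in\g_q$, formula \eqref{refl} continues $\xi^Y$ along the path, and \eqref{tang} persists. As $\xi^X$ determines $\xi^Y$, we get an injection $\g_q\to\g_{\hat q}$. Exchanging $q$ and $\hat q$ ends the proof.
\end{proof}

When algebraic frames exist, call a holomorphic map to or from an open subset of $\cM$ \emph{Nash} if it is algebraic in these frames. By Lemma~\ref{l2}, this is well defined, and a map on a connected set which is Nash near one point is Nash everywhere.

\begin{proof}[Proof of Theorem \ref{t1}, (a) and (c)]
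First, $M$ is locally algebraizable at $0$ if and only if there is an algebraic frame at $0$. Indeed, if $(\Psi,\Psi')$ is algebraic, so is $(\bar\Psi',\bar\Psi)$ by reality. By Lemma~\ref{l2}(b), $(\Psi,\bar\Psi)$ is then algebraic, which means that $\Psi^{-1}(M)$ is algebraic. The converse is clear. Part (c) now follows from Lemma~\ref{l2}(c), which also shows that $\g_q=\g$ for $q$ near $0$.

Suppose that $\Psi^{-1}(M)$ is algebraic. The map $\eps:T\to\cM$ is Nash near $0$, hence near $t^0$. So the Segre chart differs from $\Psi^{-1}$ by an algebraic map. This proves (a).
\end{proof}

\subsection{Algebraicity along chains}

From now on $q=0$. Let $\cR$ be the ring of holomorphic germs in $(t;Z,\zeta)$ whose Taylor coefficients in $(Z,\zeta)$ are algebraic functions of $t$. It is stable under differentiation, and under substitution and inversion of maps which fix $(Z,\zeta)=0$. Call a family of frames \emph{tame} if the following have their components in $\cR$:
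\begin{itemize}
\item the graphing function $\Theta$ of $u_t^{-1}(\cM)$;
\item the vector fields $\eta_j$;
\item the vector fields $u_t^*\xi$, for $\xi\in\g$.
\end{itemize}
The way in which $u_t^{-1}(\cM)$ is written as a graph is immaterial. Tameness is preserved when $u_t$ is composed on the right with a product biholomorphism which fixes $0$ and has components in $\cR$. The following is the key step.

\begin{proposition}\label{p1}
Under {\rm (A)}, the reflection of a tame family is tame. In particular, the family $(u_t)_{t\in T}$ of \S\ref{s32} is tame.
\end{proposition}

\begin{proof}
Normalization preserves tameness, so assume \eqref{norm}. Fix $(t,\tau)$. As $\chi$ varies, the graphs $w=\Theta(t;z,\chi,\tau)$ are the Segre varieties through the point $(0,\tau)$, and $\chi+c(t)$ is the part $P$ of their jets. By (A) and its invariance, each $\partial_z^\beta\Theta(t;0,\chi,\tau)$ is algebraic in $\chi$. By Lemma~\ref{l1}(a), the functions
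\begin{equation}\label{coef}
(t,s)\longmapsto\partial_z^\beta\partial_\tau^\gamma\Theta(t;0,s,0)
\end{equation}
are algebraic in $s$. Their Taylor coefficients at $s=0$ are algebraic in $t$, because $\Theta\in\cR$. By Lemma~\ref{l1}(b), they are algebraic in $(t,s)$.

It follows that $\Theta(t;z,\chi+s,\tau)$ belongs to the ring $\cR$ for the parameters $(t,s)$. So do the entries of $C_\alpha$ and $C$ after the substitution $\chi\mapsto\chi+s$. The slide does not change the $X$-components of $\eta_j$ and $u_t^*\xi$, and \eqref{refl} shows that their new $Y$-components are in $\cR$. The vector fields attached to the new parameters are the constant fields $\partial/\partial\chi_i$. For the last assertion, note that a single frame is a tame family.
\end{proof}

\begin{lemma}\label{l3}
Let $u_t$ be tame. Suppose that, in some chart of $X$, the map $t\mapsto\Psi_t(0)$ is an algebraic submersion. Then $\Psi_t$ has its components in $\cR$ in this chart. The same holds for $Y$.
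\end{lemma}

\begin{proof}
We have $\partial\Psi/\partial t^{(j)}=\partial_Z\Psi\cdot\eta_j^X$. Choose $n$ indices $j$ for which the vectors $\eta_j^X(t;0)$ are independent. Then $\partial_Z\Psi=(\partial\Psi/\partial t^{(j)})_j\cdot A$ for a matrix $A$ over $\cR$. So if the Taylor coefficients of $\Psi$ of order at most $k$ are algebraic in $t$, those of order $k+1$ are too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}(b)]
Assume (A). Restrict the family $u_t$ to $S$, and use the Segre chart on $X$, so that $\Psi_t(0)=t$. By Lemma~\ref{l3}, the family $(Z\mapsto t+Z,\ \Psi'_t)$ is tame. Once it is normalized, we have
\[
\Phi_\beta\big(t,c(t)+s\big)=\partial_z^\beta\Theta(t;0,s,0).
\]
The function $c$ is algebraic, and so is the right side, as in \eqref{coef}. Hence $\Phi_\beta$ is algebraic. The converse follows from the invariance of (A).
\end{proof}

\section{Proof of Theorem \ref{t2}}

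Since (A) is necessary, we assume it throughout. Part (a) is the case $\z=0$ of part (b).

\subsection{The orbits of the center}

Let $F^k$ be the manifold of $k$-jets of frames at points near $0$. It is a principal bundle over $\cM$. Its group $J^k$ is the algebraic group of $k$-jets of product biholomorphisms fixing $0$. For $c\in\z$, let $e^c$ be the time one flow of $c$. Fix $r>\mu\ell$. By Lemma~\ref{l2}(a), the local action $j^ru\mapsto j^r(e^c\circ u)$ of $\z$ on $F^r$ is locally free.

Choose a basis $\xi_1,\dots,\xi_\nu$ of $\g$. For a frame $u$ and $R\geq r$, put
\[
\kappa_R(u)=\big(j_0^R\,u^{-1}(\cM),\ j_0^R\,u^*\xi_1,\ \dots,\ j_0^R\,u^*\xi_\nu\big).
\]
This defines a holomorphic equivariant map from $F^{R+1}$ to a smooth algebraic variety on which $J^{R+1}$ acts algebraically. Let $O_R(u)$ be the orbit of $\kappa_R(u)$ under the kernel of $J^{R+1}\to J^r$. It is a smooth, locally closed algebraic subvariety. For a frame $\hat u$, the condition $\kappa_R(\hat u)\in O_R(u)$ depends only on $j^r\hat u$. It defines a subset $\Sigma_R(u)$ of $F^r$.

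\begin{lemma}\label{l4}
For each $u$ there is an $R$ such that, near $j^ru$, the set $\Sigma_R(u)$ is the local $\z$-orbit of $j^ru$.
\end{lemma}

\begin{proof}
Identify the tangent vectors to $F^k$ at $j^ku$ with $k$-jets of product vector fields, by $\dot u\mapsto(du)^{-1}\dot u$. The kernel $K_R$ of $d\kappa_R$ consists of the $(R+1)$-jets which, to order $R$, are tangent to $u^{-1}(\cM)$ and commute with all the $u^*\xi_i$. Let $q=u(0)$. The inverse limit of the $K_R$ corresponds under $u$ to the formal symmetries at $q$ which commute with $\g$. By Lemma~\ref{l2}, these converge and $\g_q=\g$. So the inverse limit is $u^*\z$. The $K_R$ are finite dimensional, so by the Mittag-Leffler property the image of $K_R$ in the $r$-jets equals $j^r(u^*\z)$ for large $R$. Fix such an $R$.

Take a local section $\lambda:F^r\to F^{R+1}$ through $j^{R+1}u$, and a submersion $\rho$ which defines $O_R(u)$ near $\kappa_R(u)$. Near $j^ru$, the set $\Sigma_R(u)$ is the zero set of $\rho\circ\kappa_R\circ\lambda$. By equivariance, the tangent space of $O_R(u)$ is the image under $d\kappa_R$ of the vertical space of $F^{R+1}\to F^r$. Hence the kernel of $d(\rho\circ\kappa_R\circ\lambda)$ at $j^ru$ is the image of $K_R$, namely $j^r(u^*\z)$. So $\Sigma_R(u)$ lies locally in a submanifold of dimension $\dim\z$. It contains the local orbit, because $\kappa_R(e^c\circ u)=\kappa_R(u)$, and this orbit has the same dimension.
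\end{proof}

\subsection{The abelian integral}

Represent the elements $g\in J^r$ by polynomial maps of degree at most $r$. For $\theta=(t,g)$ near $\theta^0=(t^0,\mathrm{id})$, put $u_\theta=u_t\circ g$. This family is tame by Proposition~\ref{p1}, and
\[
E(\theta)=j^ru_\theta\in F^r
\]
is a submersion. Let $b$ be the composite of $E$ with the local quotient map of $F^r$ by $\z$. Write $\eta=(du_\theta)^{-1}d_\theta u_\theta$, a $1$-form in $\theta$ with values in vector fields.

By Lemma~\ref{l4}, the fiber of $b$ through a point $\theta^1$ is locally $\{\theta:\kappa_R(u_\theta)\in O_R(u_{\theta^1})\}$. By tameness, $\theta\mapsto\kappa_R(u_\theta)$ is algebraic. So \emph{the fibers of $b$ are algebraic}. The distribution
\[
\ker db=\{\dot\theta:\ j^r\eta(\dot\theta)\in j^r(u_\theta^*\z)\}
\]
is algebraic too, again by tameness. Let $\sigma$ be the retraction along the fibers of $b$ onto a transversal affine subspace through $\theta^0$. It is algebraic by Lemma~\ref{l1}(c). We define the $\z$-valued germ $h$ by
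\begin{equation}\label{hol}
E(\theta)=e^{h(\theta)}\cdot E(\sigma(\theta)),\qquad h(\theta^0)=0.
\end{equation}
The arguments below apply to any of the choices made in this definition.

The families $u_\theta$ and $e^{h(\theta)}\circ u_{\sigma(\theta)}$ have the same $r$-jets, so their forms $\eta$ have the same $(r-1)$-jets. Since $\z$ is commutative, this gives
\[
j^{r-1}\big(u_{\sigma(\theta)}^*\,dh\big)=j^{r-1}(\eta-\sigma^*\eta).
\]
This is a linear system for $dh$ whose coefficients and right side are algebraic in $\theta$. It has maximal rank by Lemma~\ref{l2}(a). Hence $dh$ is algebraic.

\subsection{Sufficiency of (B)}

Assume (B). The fibers of $E$ are those of $(\sigma,\exp_G\circ\,h)$, so they are algebraic. The projection $(t,g)\mapsto t$ maps them locally biholomorphically onto the fibers of $\eps$ near $t^0$, which are therefore algebraic. The distribution $\ker d\eps=\{\dot t:\eta(\dot t)(0)=0\}$ is algebraic. By Lemma~\ref{l1}(c), there is a chart of $\cM$ at $0$ in which $\eps$ is algebraic near $t^0$.

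Work in this chart. The algebraic immersions
\[
t_\mu\mapsto\eps(t_1,\dots,t_\mu),\qquad t_{\mu-1}\mapsto\eps(t_1,\dots,t_{\mu-1},0)
\]
parametrize fibers of $\pi'$ and of $\pi$ respectively. All fibers near $0$ arise in this way, because $\eps_{\mu-1}$ is a submersion at the base point. The distributions $\ker d\pi'$ and $\ker d\pi$ are spanned by $\partial\eps/\partial t_\mu$ and $\partial\eps/\partial t_{\mu-1}$, evaluated along an algebraic section of $\eps_{\mu-1}$, so they are algebraic. Lemma~\ref{l1}(c) now gives charts of $X$ and $Y$ in which $\pi$ and $\pi'$ are algebraic. These charts form an algebraic frame. As shown in the proof of Theorem~\ref{t1}(a), $M$ is then locally algebraizable at $0$.

\subsection{Necessity of (B)}

We use the following form of the theorem of Weierstrass, Painlev\'e and Weil on addition theorems \cite{BVO1,BVO2}. \emph{Let $a:(\C^k,0)\to(\C^k,0)$ be a biholomorphic germ such that $a(c_1+c_2)$ is an algebraic function of $(a(c_1),a(c_2))$. Then there is a commutative complex algebraic group $G$ with Lie algebra $\C^k$ such that $\exp_G\circ\,a^{-1}$ is algebraic.} The next statement is closely related to \cite[Th\'eor\`eme 1]{GM1}.

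\begin{proposition}\label{p2}
Suppose that there is an algebraic frame at $0$, and use it as a coordinate system. Then $E$ is algebraic. Moreover, there is a commutative complex algebraic group $G$ with Lie algebra $\z$ such that $(\exp_Gc,x,y)\mapsto e^c(x,y)$ is algebraic.
\end{proposition}

\begin{proof}
We have seen that $\eps$ is algebraic near $t^0$. By Lemma~\ref{l3}, $E$ is algebraic. The local orbit $\Omega^r=\{j^r(e^c\circ u_{t^0})\}$ is the image of a fiber of $b$ under $E$, so it is an algebraic submanifold of $F^r$. The same argument applies with any $k\geq r$ in place of $r$, and the projection $\Omega^k\to\Omega^r$ is an algebraic local biholomorphism.

Let $a(c)$ be the coordinates of $j^r(e^c\circ u_{t^0})$ in a centered algebraic chart of $\Omega^r$. By the above, every Taylor coefficient of $e^c$ at $0$ is algebraic in $a(c)$. For fixed $c$, the map $e^c$ carries an algebraic frame to an algebraic frame, so it is algebraic by Lemma~\ref{l2}(b). By Lemma~\ref{l1}(b), the map $(a(c),x,y)\mapsto e^c(x,y)$ is algebraic. Since $e^{c_1+c_2}=e^{c_1}\circ e^{c_2}$, the germ $a$ satisfies the hypothesis of the theorem just quoted.
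\end{proof}

If $M$ is locally algebraizable, Proposition~\ref{p2} turns \eqref{hol} into an algebraic equation of maximal rank for $\exp_Gh(\theta)$. So (B) holds, and Theorem~\ref{t2} is proved. \qed

\section{Proof of Theorem \ref{t3}}\label{s5}

Shrink $\cM$ to a connected neighborhood of $0$ on which the rank condition for chains holds. Let $\Delta'\subset Y$ be the analytic set of those $y$ such that $\Theta_y(\cdot,y)v\equiv0$ for some vector $v\neq0$, and let $\Delta\subset X$ be its conjugate. The set of regular points is
\[
\cM^\circ=\cM\setminus\big(\pi^{-1}(\Delta)\cup\pi'^{-1}(\Delta')\big).
\]
At a point of $Q'_0=\{\Theta(0,y)=0\}$, such a vector $v$ is tangent to $Q'_0$. The finite map \eqref{jet} is generically an immersion on $Q'_0$. Hence $Q'_0\not\subset\Delta'$, and likewise $Q_0\not\subset\Delta$. In particular, $\cM^\circ$ meets every connected open subset of $\cM$ in a dense connected set. By the hypothesis and Lemma~\ref{l2}(c), there are algebraic frames at all points of $\cM^\circ$.

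\smallskip
\emph{Construction of $\phi$.} Choose $y_1\in Q'_0\setminus\Delta'$ so close to $0$ that $Q_{y_1}\not\subset\Delta$. Choose $x_1\in Q_{y_1}\setminus\Delta$ close to $0$. Let $\zeta=(\chi,\tau)$ be the chart of $Y$ centered at $y_1$ given by an algebraic frame at $(x_1,y_1)$; a Segre chart will do. After a linear change of $\zeta$, the varieties $Q'_x$, for $x$ near $0$, are graphs $\tau=\Lambda(\chi,x)$ near $y_1$. Put
\[
\phi_\beta(x)=\partial_\chi^\beta\Lambda(0,x)-\partial_\chi^\beta\Lambda(0,0).
\]
The common zero set of the $\phi_\beta$ is $\{x:Q'_x=Q'_0\}$. By essential finiteness, it reduces to $\{0\}$ near $0$. So $n$ generic linear combinations of sufficiently many $\phi_\beta$ define a finite germ $\phi:(\C^n,0)\to(\C^n,0)$.

\smallskip
\emph{Reduction to $\phi$.} The map $\zeta\circ\pi'$ is Nash near $(x_1,y_1)$. By continuation in a neighborhood of a path in $Q_{y_1}\times\{y_1\}$, it is Nash on $\cM^\circ$ near $(0,y_1)$. For $x\notin\Delta$ near $0$, the point $(x,y)$ with $\zeta(y)=(0,\Lambda(0,x))$ lies in $\cM^\circ$, and $\phi\circ\pi$ is Nash there by the implicit function theorem. By continuation in a neighborhood of a path in $\{0\}\times Q'_0$, the map $\phi\circ\pi$ is Nash on $\cM^\circ$ near $0$.

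Consequently, for a chart $Z$ at $0$, \emph{the manifold $Z(M)$ is algebraic if and only if $\phi\circ Z^{-1}$ is algebraic}. Indeed, both properties can be tested near a point $p\in M\setminus\Delta$ close to $0$ at which $d\phi$ is invertible. There each of them says that $Z\circ\pi$ is Nash at $(p,\bar p)$.

\smallskip
\emph{Conclusion.} If $\phi\circ Z^{-1}$ is algebraic, then (C) holds. Conversely, suppose that the critical values of $\phi$ lie in an algebraic hypersurface $H$. Then $\phi$ restricts to a finite unramified covering of $B\setminus H$, for a small ball $B$. Let $j$ be the inclusion of $\C^n\setminus H$ in $\C^n$. For a finite group $\Gamma$, Artin's comparison theorem \cite[Expos\'e XVI, 4.1]{SGA} says that the stalk of $R^1j_*\Gamma$ at $0$ is the same in the \'etale and the classical topologies. Apply this to a symmetric group. After shrinking $B$, our covering comes from a finite \'etale cover of the complement of $H$ in an \'etale neighborhood $U$ of $0$.

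Let $\tilde U\to U$ be the normalization of $U$ in this cover. Over $B$, both $\tilde U$ and $\phi$ are finite covers with normal total space, and they agree outside $H$. They are therefore isomorphic. So $\tilde U$ is smooth at the point above $0$, and local algebraic coordinates on $\tilde U$ give a chart $Z$ in which $\phi$ is algebraic. \qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{c1}]
In normal coordinates at $p$, the Segre varieties through $p$ are
\[
w=2i\langle z,\chi\rangle+2i\,f_p(z,\chi)+O(|z|^3).
\]
So $f_p$ is algebraic if and only if their $2$-jets at $p$ form an algebraic manifold, that is, if and only if the functions $\Phi_\beta(p,\cdot)$, $|\beta|\leq2$, are algebraic. This gives the first assertion. A subset of $M$ of positive measure is not contained in a countable union of proper complex analytic sets. By Lemma~\ref{l1}(a), the hypothesis of the converse therefore implies (A) near some point. Apply Theorems~\ref{t2}(a) and~\ref{t1}(c).
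\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
(a) Under a change of coordinates $(f,g)$ with Jacobian $J$, the pair $(P,\Phi)$ becomes
\[
\left(\frac{g_z+g_wP}{f_z+f_wP},\ \frac{J\Phi+\text{a cubic in }P}{(f_z+f_wP)^3}\right).
\]
For fixed $(z,w)$, the span of the monomials $P^i\Phi^j$, $i+3j\leq D$, is thus preserved up to the factor $(f_z+f_wP)^{-D}$. So $W_D$ is multiplied by a nonvanishing function. It vanishes identically exactly when these monomials are linearly dependent for each $(z,w)$. By the proof of Lemma~\ref{l1}(a), this happens for some $D$ if and only if (A) holds. Apply Theorem~\ref{t2}(a).

Suppose now $\z\neq0$. A nonzero infinitesimal automorphism is a contact vector field, so it is transversal to the complex tangent at a generic point. Straightening a central one to $\partial_w$ makes $M$ rigid. A change $(z,w)\mapsto(f(z),\pm w+g(z))$ then gives the form stated in (b). Every infinitesimal automorphism has the form $f(z)\partial_z+g(z)\partial_w$, and $g$ is a real constant if $f\equiv0$. If $\dim\z\geq2$, two central fields can therefore be straightened to $\partial_z,\partial_w$ at a generic point, and $M$ becomes a tube. All its infinitesimal automorphisms are then constant. They are real, since the base is not a line. So $\dim\z=2$.

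(b) Here $\cM$ is $w-\tau=2i\varphi(z,\chi)$. A connected algebraic group of dimension one is $\C$, $\C^*$ or an elliptic curve. So the stated condition means that $\exp_G(2i\varphi)$ is algebraic for some $G$ with Lie algebra $\C$. If it holds, $\cM$ is algebraic in the charts $(z,\exp_Gw)$ and $(\chi,\exp_G\tau)$.

Conversely, take an algebraic frame and the group $G$ of Proposition~\ref{p2}. Move algebraic curves through $0$ in $X$ and in $Y$, transversal to the orbits, by the flow of $\z$. This gives coordinates
\[
z_1=f_1(z),\quad w_1=w+g_1(z),\qquad \chi_1=f_2(\chi),\quad\tau_1=\tau+g_2(\chi),
\]
centered at $0$, such that $\cM$ is algebraic in $(z_1,\exp_Gw_1,\chi_1,\exp_G\tau_1)$. Its equation is $w_1-\tau_1=\psi$, where $\psi=2i\varphi+g_1-g_2$. So $\exp_G\psi$ is algebraic in $(z_1,\chi_1)$. Since $2i\varphi=\psi-\psi|_{z=0}-\psi|_{\chi=0}$, the same is true of $\exp_G(2i\varphi)$, and hence of $d\varphi$. Then $z=\varphi_\chi(z,0)$ is algebraic in $z_1$, and $\chi=\varphi_z(0,\chi)$ is algebraic in $\chi_1$. So $\exp_G(2i\varphi)$ is algebraic in $(z,\chi)$.

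(c) Here $\cM=\{x-y\in2i\,C_\C\}$, where $C_\C$ is the complexified curve. If $M$ is locally algebraizable, Proposition~\ref{p2} shows that $(\exp_Gx,\exp_Gy)$ gives an algebraic frame for some $G$. For any $G$, this happens exactly when $\exp_G(2i\,C_\C)$ is algebraic. The factor $2i$ is absorbed in the identification of the Lie algebra with $\C^2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
(a) Put $\varphi(a)=a+\log(1+a)$, so that $\cM$ is $w-\tau=2i\varphi(z\chi)$. Both $w'$ and $w''$ are rational in $\chi$, so (A) holds. By Theorem~\ref{t1}(c), it suffices to exclude an algebraic frame at $0$. Suppose that there is one.

For fixed $y=(\chi,\tau)$, the slope $-2iz\varphi'(z\chi)$ of $Q'_x$ at $y$ is a Nash function of $x\in Q_y$. It is a nonconstant rational function of $z$, so $z$ is Nash on every $Q_y$. Two transversal algebraic one-parameter families of Segre curves give Nash coordinates on $X$ in which $z$ is separately algebraic. By Lemma~\ref{l1}, $z$ is Nash. So is $\chi$.

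Fix a small $z_1\neq0$. From $x=(0,w)$, pass successively to
\[
y=(0,w),\quad x=(z_1,w),\quad y=\big(a/z_1,\,w-2i\varphi(a)\big),\quad x=\big(0,\,w-2i\varphi(a)\big).
\]
Each point is the point of the Segre curve of the previous one with a prescribed value of $z$ or $\chi$. So the last point is a Nash function of the first point and of $a$. Doing this twice from $x=0$, we find that the curve $\varphi(a_1)+\varphi(a_2)=0$ is algebraic. On this curve $e^{-a_1-a_2}=(1+a_1)(1+a_2)$, and $a_1+a_2$ is not constant. This is impossible, since the exponential of a nonconstant algebraic function is transcendental.

(b) The map $\phi_0(z,w)=(z^2+e^w-1,w)$ sends the hypersurface into $\im w=|z|^2$, and is a local biholomorphism where $z\neq0$. If the hypersurface were algebraic in a chart $Z$ at $0$, then $\phi_0\circ Z^{-1}$ would be algebraic by Lemma~\ref{l2}(b). But its critical values form the transcendental curve $\{(e^w-1,w)\}$.
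\end{proof}

\end{document}
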